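# Feedback Vertex Set has a kernel with a subquadratic number of vertices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic kernel with $O(k^{11/7+\varepsilon})$ vertices for Feedback Vertex Set on arbitrary undirected graphs, for every fixed $\varepsilon>0$. The best previous bound was quadratic. We also show that $k\,(\delta^{-1}\log k)^{O(1)}$ vertices suffice to distinguish feedback vertex number at most $k$ from more than $(1+\delta)k$.

## 1. Introduction

A *feedback vertex set* of a graph $G$ is a set $S$ of vertices such that $G-S$ is a forest. Let $\mathrm{fvs}(G)$ be the minimum size of such a set. Feedback Vertex Set asks whether $\mathrm{fvs}(G)\le k$. A *kernel* is a polynomial-time algorithm that maps $(G,k)$ to an equivalent instance whose size and parameter are bounded by a function of $k$ [8].

**Previous results.** For planar graphs, Bonamy and Kowalik [6] gave a kernel with $13k$ vertices. For general graphs, the number of vertices was reduced from $O(k^{11})$ (Burrage et al. [7]) to $O(k^3)$ (Bodlaender [5]), then to $4k^2$ (Thomassé [15], in 2009), and then to $2k^2+k$ (Iwata [11]).

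Dell and van Melkebeek [9] excluded kernels with $O(k^{2-\varepsilon})$ *edges* unless $\mathrm{coNP}\subseteq\mathrm{NP/poly}$. This does not determine the number of vertices: Vertex Cover obeys the same lower bound, yet has a kernel with $2k$ vertices [12]. To our knowledge, it has remained open whether Feedback Vertex Set has a kernel with $O(k^{2-\varepsilon})$ vertices. We show that it does.

**Theorem 1.** For every fixed $\varepsilon>0$, a deterministic polynomial-time algorithm maps a multigraph $G$ and an integer $k\ge2$ to a simple graph $G'$ with $O(k^{11/7+\varepsilon})$ vertices and an integer $k'\le |V(G')|$, such that
$$\mathrm{fvs}(G)\le k\iff \mathrm{fvs}(G')\le k'.$$

If a small gap is allowed, a near-linear number of vertices suffices.

**Theorem 2.** A deterministic polynomial-time algorithm maps $G$, $k\ge 2$ and a rational $\delta\in(0,1]$ to a simple graph $G'$ with $O(k\,\delta^{-5}\log^{c}k)$ vertices and an integer $k'$, such that
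$$\mathrm{fvs}(G)\le k\ \Longrightarrow\ \mathrm{fvs}(G')\le k'\ \Longrightarrow\ \mathrm{fvs}(G)\le(1+\delta)k.$$
Here $c$ is an absolute constant.

As the standard definition permits, $k'$ may exceed $k$. The kernels of [6, 11, 15] have $k'\le k$, and we do not obtain that additional property. Our output may also have more than $k^2$ edges.

**Method.** We re-encode the instance. Sheng and Xiao [14] recently used re-encoding, also with a growing parameter, to reduce the number of elements in kernels for $d$-Hitting Set. Their result does not apply here, because cycles have unbounded length. Also, their encodings use any number of clauses of width $d\ge 3$, whereas we can afford this only for width two.

We start with a feedback vertex set $X$ of size at most $2k$ and cut the forest $G-X$ into small pieces. For any solution $S$, only $O(k)$ pieces have two edges to $X\setminus S$. A certificate can list these pieces. The difficulty is to check that the list is complete without spending a variable on each of the up to $\Theta(k^2)$ pieces.

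A hash filter performs this check at the vertices of $X\setminus S$ that meet few listed pieces. A decomposition lemma shows that only about $k^{5/7}$ vertices remain. For those, we check completeness by evaluating one quadratic form, whose matrix is stored on the edges of Ruzsa–Szemerédi graphs [13].

**Notation.** We may assume $k\le|V(G)|$. A *word* has $O(\log k)$ bits, and $\tilde O$ hides a fixed power of $\log k$. For Theorem 1, fix a small constant $\eta>0$. We write $f\lesssim g$ if $f=O(k^{C\eta}g)$ for an absolute constant $C$. All numerical parameters below are polynomially bounded in $k$, and all constructions take polynomial time.

## 2. Circuits with free binary clauses

A *system* consists of a Boolean circuit of fan-in at most two and a set of clauses. Each clause has one or two literals, and its variables are *wires* (inputs or gates) of the circuit. The system is *satisfiable* if some input makes all clauses true. Its *cost* is the number of wires. Clauses are not counted.

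**Lemma 3.** From a system of cost $w\ge1$ one can compute a simple graph $G'$ with at most $8w$ vertices and an integer $0\le k'\le|V(G')|$, such that $\mathrm{fvs}(G')\le k'$ if and only if the system is satisfiable.

*Proof.* We first build the usual conflict graph $J$, whose vertices are partial assignments. For an input wire, create a vertex for each of its two values. For a gate, create a vertex for each correct assignment to the gate and its predecessors; there are at most four. Discard the vertices that falsify a clause. Join two vertices if they disagree on a wire or together falsify a clause.

The vertices created for one wire form a clique. Hence the independence number satisfies $\alpha(J)\le w$, with equality exactly when the system is satisfiable.

Obtain $G'$ by replacing each vertex of $J$ with two adjacent twins, and each edge with the four edges between the corresponding pairs. Then $\alpha(G')=\alpha(J)$. Forests are bipartite, so an induced forest of $G'$ has at most $2\alpha(J)$ vertices. The twins of a maximum independent set of $J$ attain this bound. Therefore
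$$\mathrm{fvs}(G')=2|V(J)|-2\alpha(J).$$
Put $k'=2|V(J)|-2w$. If this is negative, output a triangle with $k'=0$. ∎

To *guess* a value is to add input wires for it. To *test* a computed bit is to add a unit clause. To *enforce* a condition on existing wires is to add wires and clauses that can be satisfied exactly when the condition holds.

**List operations.** Lists have a fixed capacity and are padded with blanks. A list of $L$ words can be sorted with $\tilde O(L)$ gates [2]. Sorting and scanning give the following operations at cost $\tilde O(L)$, where $L$ is the total length of the inputs and outputs:

- removing duplicates, and counting or ranking entries with equal keys;
- answering a list of queries to a key–value table (sort table and queries together, copy values forward, and sort back);
- testing inclusion between lists, and converting between lists and characteristic vectors.

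We can also enforce that a list of $L$ edges forms a forest, at cost $\tilde O(L)$. Guess an integer label for each vertex that occurs. Test that the ends of every edge have different labels, and that no vertex is the higher end of two edges. Depths in a rooted forest pass this test. On a cycle, a vertex of maximum label fails it.

## 3. Three tools

### 3.1 Checking that lists are complete

Let $y_1,\dots,y_a$ be wires. Suppose there are $b$ *sites*. Each site $x$ has wires holding an enable bit and a list $E_x$ of at most $\Delta\ge1$ words. For each site $x$ and word $t$, a set $W(x,t)\subseteq\{y_1,\dots,y_a\}$ is fixed in advance; it is empty unless specified. Say that $t$ is *triggered at $x$* if some wire in $W(x,t)$ has value 1.

**Lemma 4.** At cost $\tilde O((a+b)\Delta)$ one can enforce that, for every enabled site $x$, every word triggered at $x$ belongs to $E_x$.

The construction is a variant of a Bloom filter [4]. As in [14], the satisfying assignment chooses the hash functions.

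*Proof.* Let words have $\ell$ bits. Identify a binary string $w$ of length at most $\ell$ with the integer whose binary expansion is $1w$.

Let $\Pi_x$ consist of the empty string and all prefixes of members of $E_x$, including the members themselves. Let $\Lambda_x$ consist of the strings of length at most $\ell$ that lie outside $\Pi_x$ and extend a member of $\Pi_x$ by one bit. Then $|\Pi_x|\le\Delta\ell+1$ and $|\Lambda_x|\le2|\Pi_x|$. The circuit computes both lists.

Let $P$ be the set of the first $2\ell(\Delta\ell+1)$ primes, so that $\max P=\tilde O(\Delta)$. Choose $g=O(\log k)$ with $2^g>2b(\Delta\ell+1)$. Guess $p_1,\dots,p_g$, test that they belong to $P$, and test:

> (∗) For every $x$ and every $w\in\Lambda_x$, there is a $j$ such that $w$ is congruent modulo $p_j$ to no member of $\Pi_x$.

Such primes exist for any lists. A nonzero difference of two of our integers has at most $\ell$ prime divisors. So a uniformly random prime from $P$ fails for a given pair $(x,w)$ with probability at most $1/2$, and a union bound applies.

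For $i\le a$, $j\le g$, $p\in P$, each site $x$, and $0\le c<\max P$, compute
$$u_{i,j,p}=y_i\wedge[p_j=p],$$
$$z_{x,j,c}=[x\text{ is disabled}]\vee[c=w\bmod p_j\text{ for some }w\in\Pi_x].$$
The total cost is $\tilde O((a+b)\Delta)$. Whenever $y_i\in W(x,t)$ and $w$ is a prefix of $t$, add the clauses
$$u_{i,j,p}\rightarrow z_{x,j,\,w\bmod p}\qquad(j\le g,\ p\in P).$$

If the lists are complete, all these clauses hold. Conversely, suppose that $t\notin E_x$ is triggered by $y_i$ at an enabled site $x$. The shortest prefix $w$ of $t$ outside $\Pi_x$ belongs to $\Lambda_x$. For the index $j$ given by (∗), the clause with $p=p_j$ is false. ∎

### 3.2 Reading records

We use the expanders of Guruswami, Umans and Vadhan [10]. For fixed $\eta>0$ and $2\le K\le m$, they construct in polynomial time a bipartite graph with left side $[m]$, left degree $D=(\log m)^{O_\eta(1)}$, and at most $D^2K^{1+\eta}$ right vertices, in which every set $A$ of at most $K$ left vertices has at least $D|A|/2$ neighbours. Duplicating the right side and applying Hall's theorem gives the following. (The cases $K=1$ and $K>m$ are trivial.)

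**Fact 5.** One can construct a bipartite graph with left side $[m]$, left degrees $\lesssim1$, and $\lesssim K$ right vertices, in which every set of at most $K$ left vertices can be matched into the right side.

**Lemma 6.** Fix $m$ records of $R$ words each. Given wires holding a list $I$ of at most $f$ distinct indices, one can enforce that further wires hold the records indexed by $I$, at cost $\lesssim m+fR$.

*Proof.* Apply Fact 5 with $K=f$. Guess a register of $R$ words for every right vertex $v$, and a bit $e_{iv}$ for every edge $iv$. Add clauses saying that $e_{iv}=1$ forces each bit of register $v$ to equal the corresponding bit of record $i$. These clauses are binary because the records are constants.

For each $i\in I$, guess a neighbour $v$, test that $e_{iv}=1$, and copy register $v$ to the output. These are list operations. The clauses guarantee that the output is correct. A matching of $I$ shows that they can be satisfied. ∎

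### 3.3 Evaluating a quadratic form on a sparse vector

We use Behrend's construction [3]. It gives, in time polynomial in $p$, distinct integers $b_1,\dots,b_p\in[M]$ with $M\le p\,2^{O(\sqrt{\log p})}$, such that $b_j+b_{j_1}=2b_{j_2}$ only if $j=j_1=j_2$.

**Lemma 7.** Fix an $X\times X$ matrix $A$ of nonnegative integers of $O(\log k)$ bits, where $1\le|X|\le2k$. Let $\sqrt k\le s\le2k$. Given wires describing a set $H\subseteq X$ with $|H|\le s$, one can enforce that a further word equals $\sum_{x,x'\in H}A(x,x')$, at cost $\lesssim s^{3/2}k^{1/2}$.

*Proof.* Put $h=\lceil\sqrt{2k/s}\,\rceil$ and $q=h^2$. Then $q=O(k/s)=O(s)$.

Apply Fact 5 with left side $X$ and $K=s$. Split the neighbourhood of each right vertex into sequences of length $q$, padding the last one by repetition. This gives sequences $X_1,\dots,X_p$ with $p\lesssim s+k/q\lesssim s$. By the matching property, there are $\sigma_1,\dots,\sigma_p\in[q]$ with
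$$H\subseteq\{X_i[\sigma_i]:i\in[p]\}.$$
Guess the $\sigma_i$ and test this inclusion, at cost $\tilde O(pq+k)\lesssim k$. For each $x\in H$, mark the first $i$ with $X_i[\sigma_i]=x$.

It now suffices to guess values $o_{ij}$ and enforce
$$o_{ij}=A(X_i[\sigma_i],X_j[\sigma_j])\qquad(i,j\in[p]),\tag{1}$$
since we can then sum over the marked $i$ and $j$. We treat each bit position separately, so assume that $A$ is a 0/1 matrix.

Fix a bijection $c\mapsto(c',c'')$ from $[q]$ to $[h]^2$. For each $i$, compute two arrays of bits $L_i(u,d,\beta)$ and $R_i(u,d)$, indexed by $u\in[q+2M]$, $d\in[h]$ and $\beta\in\{0,1\}$. The entries equal to 1 are exactly
$$L_i(\sigma_i+b_j,\ \sigma_j',\ o_{ij})\quad\text{and}\quad R_i(\sigma_i+2b_j,\ \sigma_j'')\qquad(j\in[p]).$$
These arrays are characteristic vectors of lists. Their total cost is
$$\tilde O\big(p(q+M)h\big)\lesssim s^2h\lesssim s^{3/2}k^{1/2}.$$

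For all $i,j\in[p]$ and $a,c\in[q]$, add the clause
$$\neg L_i\big(a+b_j,\ c',\ 1-A(X_i[a],X_j[c])\big)\ \vee\ \neg R_i(a+2b_j,\ c'').\tag{2}$$
If $o_{ij}$ violates (1), then (2) is false for $a=\sigma_i$ and $c=\sigma_j$.

Conversely, suppose that a clause (2) is false. Its two array entries were set to 1 by some indices $j_1$ and $j_2$, so
$$a+b_j=\sigma_i+b_{j_1},\qquad a+2b_j=\sigma_i+2b_{j_2}.$$
Subtracting gives $b_j+b_{j_1}=2b_{j_2}$. Hence $j=j_1=j_2$ and $a=\sigma_i$. The other coordinates now give $c=\sigma_j$ and $o_{ij}=1-A(X_i[\sigma_i],X_j[\sigma_j])$. So (1) is violated. ∎

## 4. Decomposing the graph

Apply Iwata's kernel [11]. It returns an equivalent instance with at most $2k^2+k$ vertices, at most $4k^2$ edges, and parameter at most $k$. Add disjoint triangles to restore the parameter to $k$.

Run the polynomial-time 2-approximation of Bafna, Berman and Fujito [1]. Either the answer is already determined, or we obtain a feedback vertex set $X$ with $1\le|X|\le2k$. Then subdivide every edge twice, which preserves $\mathrm{fvs}$. From now on, $G$ denotes the resulting simple graph.

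The graph $G$ has $n=O(k^2)$ vertices, $X$ is independent, and every vertex of the forest $F=G-X$ has at most one neighbour in $X$. We use the following terms.

- A *port* is a vertex of $F$ with a neighbour in $X$. That neighbour is its *owner*.
- Given $B\subseteq V(F)$, the *pieces* are the components of $F-B$.
- Given $S\subseteq V(G)$, a port is *live* if its owner is not in $S$. A piece is *crowded* if it contains at least two live ports.
- A *solution* is a feedback vertex set of size at most $k$.

**Lemma 8.** Let $S$ be a solution and $B\subseteq V(F)$. Let $Q_1,\dots,Q_m$ be disjoint sets, each containing at least two live ports. Suppose that each $Q_i$ is a piece, or a union of pieces with a common neighbour in $B\setminus S$. Then $m\le3k$. In particular, at most $3k$ pieces are crowded.

*Proof.* At most $k$ of the sets meet $S$. In each of the others, join two live ports by a path, using the common neighbour if necessary, and add the edges to their owners. Since $G-S$ is a forest, the result is a path in $G-S$ with distinct ends in $X$. These paths are edge-disjoint, because no edge joins two different pieces.

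Regard each path as an edge between its ends. The resulting multigraph on $X$ is acyclic: a cycle would give a nonempty set of edges of $G-S$ in which all degrees are even. So there are at most $|X|\le2k$ paths. ∎

The next lemma finds a set $X_0$ that every solution almost entirely contains. Once $X_0$ is ignored, every piece has few ports.

**Lemma 9.** Given an integer $r\ge1$, one can compute $X_0\subseteq X$, a set $B_0\subseteq V(F)$ of size $O(kr\log^2k)$, and an integer $s_0=O((k/r)\log^2k)$ such that:

(a) every component of $F-B_0$ has fewer than $r$ ports with owners outside $X_0$;

(b) every solution $S$ satisfies $|X_0\setminus S|\le s_0$.

*Proof.* Start with $X_0=B_0=\emptyset$. Call a port *free* if its owner is outside $X_0$. The *weight* of a component of $F-B_0$ is its number of free ports. A component is *large* if its weight is at least $r$.

We proceed in rounds until no component is large. At the start of a round, divide the large components into classes with weights in $[\rho,2\rho)$, for $\rho=r,2r,4r,\dots$. Process all classes simultaneously, using the state at the start of the round. For a class with $m$ components:

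1. If $m<kr$, add to $B_0$ a weighted centroid of each component. This is a vertex whose removal leaves parts of at most half the weight.
2. If $m\ge kr$, add to $X_0$ every vertex that owns at least $m\rho/(8k)$ free ports in the class.

Let $\Psi$ be the sum of the squared weights of the large components. In case 1, the contribution of the class to $\Psi$ at least halves. In case 2, at most $2k\cdot m\rho/(8k)=m\rho/4$ ports of the class remain free. Its contribution therefore falls from at least $m\rho^2$ to at most $2\rho\cdot m\rho/4=m\rho^2/2$.

Initially $\Psi\le n^2$. Hence there are $O(\log k)$ rounds, and $O(\log^2k)$ classes are processed in total. This proves (a) and the bound on $|B_0|$.

For (b), fix a solution $S$ and an application of case 2. By Lemma 8, the class contains at most $m+3k\cdot2\rho$ ports that are both free and live. Every added vertex outside $S$ owns at least $m\rho/(8k)$ of them. So the number of added vertices outside $S$ is at most
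$$\frac{8k(m+6k\rho)}{m\rho}=\frac{8k}{\rho}+\frac{48k^2}{m}\le\frac{56k}{r}.$$
Take $s_0$ to be $\lfloor56k/r\rfloor$ times the number of applications of case 2. ∎

We also use two standard operations on the forest $F$, with its trees rooted arbitrarily. Enlarging $B_0$ by either of them preserves (a).

- **Cutting.** One can remove at most $n/R$ vertices so that all components have at most $R$ vertices. To do so, repeatedly choose a deepest vertex whose remaining subtree has more than $R$ vertices, and discard that subtree.
- **Closure.** Closing a set under lowest common ancestors at most doubles its size. If $B$ is closed, each piece has at most one neighbour in $B$ above it and at most one below it. In particular, at most $|B|$ pieces have two neighbours in $B$.

Since $F$ is a forest, a piece has exactly one edge to each of its neighbours in $B$.

## 5. Proof of Theorem 1

Set
$$r=\lceil k^{2/7}\rceil,\qquad \Delta=r^2,\qquad R=\lceil\sqrt k\,\rceil .$$
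Apply Lemma 9, and put $s=\min\{2k,\ s_0+\lceil3k/r\rceil\}$. Then $\sqrt k\le s=\tilde O(k^{5/7})$.

By cutting and closure, extend $B_0$ to a set $B$ of size $O(k^{3/2})$ such that every piece has at most $R$ vertices and at most two neighbours in $B$.

We group the pieces into *clusters*. A piece with two neighbours in $B$ is a cluster by itself. Group the other pieces by their neighbourhood in $B$, which is empty or a single vertex. Greedily split each group into clusters of at most $2R$ vertices, so that all but at most one have at least $R$ vertices. There are at most $2|B|+1+n/R=O(k^{3/2})$ clusters.

The *record* of a cluster lists its vertices, the piece containing each vertex, the owners of its ports, and all edges incident with the cluster. It has $O(R)$ words.

### The system

**Step 1.** Guess a set $S$ of at most $k$ vertices and a set of at most $7k$ clusters. Call these clusters *open* and the others *closed*. Read the records of the open clusters by Lemma 6. Test that every vertex of $S$ lies in $X$, in $B$, or in an open cluster. Compute $y_x=[x\notin S]$ for all $x\in X$.

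**Step 2.** For $x\in X\setminus(S\cup X_0)$, let $E_x$ be the set of crowded pieces in open clusters in which $x$ owns a port. Call such a vertex $x$ *light* if $|E_x|\le\Delta$. The records determine these sets by list operations.

Apply Lemma 4 with sites $X$. A light vertex $x$ is enabled and has the list $E_x$ of piece names. The other sites are disabled and have empty lists. For a piece $T$, put
$$W(x,T)=\{y_{x'}: T\text{ has two distinct ports with owners }x\text{ and }x'\}.$$
Here $x'=x$ is allowed.

**Step 3.** Let $H$ be the set of vertices of $X\setminus S$ that are not light. Test that $|H|\le s$.

Let $A(x,x')$ be the number of ordered pairs of distinct ports that lie in a common piece and have owners $x$ and $x'$, respectively. This matrix does not depend on any guess. Let $h(T)$ be the number of ports of $T$ with owners in $H$. Using Lemma 7 for the left side and the records for the right side, test
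$$\sum_{x,x'\in H}A(x,x')=\sum_{T\text{ in an open cluster}}h(T)\big(h(T)-1\big).\tag{3}$$
The left side equals the sum of $h(T)(h(T)-1)$ over all pieces. So (3) holds exactly when $h(T)\le1$ for every piece in a closed cluster.

**Step 4.** Call a cluster *anchored* if it has a neighbour in $B\setminus S$. For each cluster $Q$, guess a list $E_Q$ containing at most one pair $(p,x)\in V(F)\times X$.

Apply Lemma 4 with the clusters as sites and with list capacity 1. Enable exactly the closed anchored clusters. Put $W(Q,(p,x))=\{y_x\}$ when $p$ is a port of $Q$ with owner $x$.

**Step 5.** Form a graph $G^*$ as follows. Start with the subgraph of $G$ induced by $X$, $B$ and the open clusters. For each closed anchored cluster $Q$, add a vertex $v_Q$ adjacent to the neighbours of $Q$ in $B$. If $E_Q=\{(p,x)\}$, also join $v_Q$ to $x$. Enforce that $G^*-S$ is a forest.

### Cost

The graph $G[X\cup B]$ has at most $2|B|$ edges. We hard-wire these edges and the neighbours in $B$ of every cluster. The graph $G^*$ has $O(k^{3/2})$ edges. The costs are therefore:

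| Steps | Cost |
|---|---|
| 1, 4, 5 | $\lesssim k^{3/2}+kR\lesssim k^{3/2}$ |
| 2 | $\lesssim kR+k\Delta\lesssim k^{11/7}$ |
| 3 | $\lesssim kR+s^{3/2}k^{1/2}\lesssim k^{15/14+1/2}=k^{11/7}$ |

For sufficiently small $\eta$, the total is $O(k^{11/7+\varepsilon})$.

### Correctness

**Claim 10.** Suppose that $S$ meets no closed cluster, no closed cluster contains a crowded piece, and each closed anchored cluster has at most one live port. Let $G^\circ$ be the graph of Step 5 when, for each closed anchored cluster $Q$, the list $E_Q$ consists exactly of its live ports paired with their owners. Then $G-S$ is a forest if and only if $G^\circ-S$ is a forest.

*Proof.* A piece joined to the rest of $G-S$ by at most one edge meets no cycle and can be deleted. This applies to every piece of a closed cluster that is not anchored.

Now let $Q$ be closed and anchored. If $Q$ has several pieces, each has just one neighbour in $B$, so those without a live port can be deleted. Keep one piece of $Q$, choosing the one with the live port if there is one.

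Contract the kept piece to a vertex $v_Q$. The piece is an induced tree, and its outgoing edges in $G-S$ have distinct outer ends. So contraction neither creates nor destroys the existence of a cycle. Doing this for all $Q$ yields $G^\circ-S$. ∎

**If the system is satisfiable, then $G$ has a solution.** Take a satisfying assignment. Let $T$ be a crowded piece, with two live ports owned by $x$ and $x'$.

- If one owner, say $x$, is light, then $T$ is triggered at $x$. Step 2 gives $T\in E_x$, so $T$ lies in an open cluster.
- Otherwise $x,x'\in H$, so $h(T)\ge2$. By (3), $T$ again lies in an open cluster.

By Step 4, each closed anchored cluster $Q$ has at most one live port, and any such port appears in $E_Q$ with its owner. Thus Claim 10 applies, and $G^\circ\subseteq G^*$. By Step 5, $G^\circ-S$ is a forest. Hence $S$ is a solution.

**If $G$ has a solution $S$, then the system is satisfiable.** Open every cluster that meets $S$, contains a crowded piece, or is anchored and has at least two live ports. By Lemma 8, this opens at most $k+3k+3k=7k$ clusters. So Step 1 can be satisfied.

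A piece triggered at a light vertex $x$ is crowded and has a port owned by $x$. It therefore belongs to $E_x$, and Step 2 can be satisfied.

There are at most $3k$ crowded pieces. By Lemma 9(a),
$$\sum_{x\in X\setminus(S\cup X_0)}|E_x|\le3kr.$$
Together with Lemma 9(b), this gives $|H|\le s_0+3kr/\Delta=s_0+3k/r$. Also $|H|\le2k$, so $|H|\le s$. No piece in a closed cluster is crowded, so (3) holds.

In Step 4, give each closed anchored cluster its true list. Then $G^*=G^\circ$, and Step 5 can be satisfied by Claim 10.

Lemma 3 now converts the system into the required instance. ∎

## 6. Proof of Theorem 2

The preprocessing of Section 4 preserves the answer at threshold $k$. Here we also need to transfer the upper bound $(1+\delta)k$ back to the input. Every step of Iwata's algorithm [11, Algorithm 1] either preserves $\mathrm{fvs}$ and the parameter, or deletes one vertex and decreases the parameter by one. We added one triangle for each decrease. Hence the feedback vertex number of the input is at most $\mathrm{fvs}(G)$, and it suffices to prove the theorem for the preprocessed graph $G$.

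If $\delta<1/k$, then $G$ itself has $O(k/\delta)$ vertices and we output $(G,k)$. Otherwise, apply Lemma 9 with $r=O(\delta^{-1}\log^2k)$ large enough that $s_0+k/r\le\delta k$. Let $B$ be the closure of $B_0$, and put $U=(X\setminus X_0)\cup B$. Then $|U|=O(kr\log^2k)$. In $G-X_0$, each piece is joined to $U$ by at most $r+1$ edges.

Simplify $G-X_0$ by exhaustively applying two standard rules, both of which preserve $\mathrm{fvs}$:

- Delete a vertex outside $U$ of degree at most one.
- If a vertex outside $U$ has degree two and no neighbour in $U$, replace it by an edge between its neighbours.

Call the resulting simple graph $G_1$, and keep the name *pieces* for the components of $G_1-U$. A vertex with at most two neighbours in its piece must now have an edge to $U$. Hence each piece has at most $2(r+1)$ vertices and at most $3(r+1)$ incident edges, counting its internal edges.

Put $k_1=\min\{k,\ k+s_0-|X_0|\}$. By Lemma 9(b), $\mathrm{fvs}(G)\le k$ implies $\mathrm{fvs}(G_1)\le k_1$. If $k_1<0$, output a no-instance. Otherwise set
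$$\Delta=\big\lceil 3r(r+1)^2(k+|U|)/k\big\rceil=O(r^4\log^2k).$$

**The system.** Guess $S\subseteq V(G_1)$ with $|S|\le k_1+k/r$, and compute $y_u=[u\notin S]$ for $u\in U$. For each $u\in U$, guess a list $E_u$ of at most $\Delta$ unordered pairs of vertices.

Apply Lemma 4 with sites $U$, enabling those outside $S$. For an edge $e$ incident with a piece $T$, put
$$W(u,e)=\{y_{u'}: T\text{ has two distinct edges to }U\text{, ending at }u\text{ and }u'\}.$$
Finally, take the edges of $G_1[U]$ and all listed pairs, remove duplicates and pairs meeting $S$, and enforce that the result is a forest. The cost is
$$\tilde O(k+|U|\Delta)=\tilde O(kr^5)=\tilde O(k\delta^{-5}).$$

Call a piece *active* if at least two edges join it to $U\setminus S$. The edges triggered at $u\in U\setminus S$ are exactly those incident with active pieces adjacent to $u$.

**Suppose the system is satisfiable.** A cycle in $G_1-S$ can use only edges of $G_1[U]$ and edges incident with active pieces. All edges of the latter kind are listed, so no such cycle exists. Therefore
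$$\mathrm{fvs}(G)\le|X_0|+k_1+k/r\le k+s_0+k/r\le(1+\delta)k.$$

**Suppose $\mathrm{fvs}(G)\le k$.** Take a feedback vertex set $S$ of $G_1$ with $|S|\le k_1\le k$. At most $k$ active pieces meet $S$. Contract each of the other active pieces to a vertex. Their edges to $U\setminus S$ form a bipartite forest in which each contracted vertex has degree at least two. So there are at most $|U|$ of them.

The total number of triggered edges, summed over the enabled sites, is thus at most $3(r+1)^2(k+|U|)\le\Delta k/r$. Hence at most $k/r$ enabled sites have more than $\Delta$ triggered edges. Add these sites to $S$. This triggers no new edges.

Now list exactly the triggered edges at every enabled site, and leave the other lists empty. All listed pairs are edges of $G_1$, so the forest condition holds and the system is satisfiable. Lemma 3 completes the proof. ∎

## 7. Open questions

We do not know whether the near-linear bound of Theorem 2 can be achieved without a gap. We also do not know whether a subquadratic number of vertices is possible under the additional requirement $k'\le k$.

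## References

1. V. Bafna, P. Berman, T. Fujito. A 2-approximation algorithm for the undirected feedback vertex set problem. *SIAM J. Discrete Math.* 12 (1999).
2. K. E. Batcher. Sorting networks and their applications. *AFIPS Spring Joint Computer Conference*, 1968.
3. F. A. Behrend. On sets of integers which contain no three terms in arithmetical progression. *Proc. Natl. Acad. Sci. USA* 32 (1946).
4. B. H. Bloom. Space/time trade-offs in hash coding with allowable errors. *Comm. ACM* 13 (1970).
5. H. L. Bodlaender. A cubic kernel for feedback vertex set. *STACS* 2007.
6. M. Bonamy, Ł. Kowalik. A 13k-kernel for planar feedback vertex set via region decomposition. arXiv:1410.8336.
7. K. Burrage, V. Estivill-Castro, M. Fellows, M. Langston, S. Mac, F. Rosamond. The undirected feedback vertex set problem has a poly(k) kernel. *IWPEC* 2006.
8. M. Cygan et al. *Parameterized Algorithms*. Springer, 2015.
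9. H. Dell, D. van Melkebeek. Satisfiability allows no nontrivial sparsification unless the polynomial-time hierarchy collapses. *J. ACM* 61(4) (2014).
10. V. Guruswami, C. Umans, S. Vadhan. Unbalanced expanders and randomness extractors from Parvaresh–Vardy codes. *J. ACM* 56(4) (2009).
11. Y. Iwata. Linear-time kernelization for feedback vertex set. *ICALP* 2017; arXiv:1608.01463.
12. G. L. Nemhauser, L. E. Trotter. Vertex packings: structural properties and algorithms. *Math. Programming* 8 (1975).
13. I. Z. Ruzsa, E. Szemerédi. Triple systems with no six points carrying three triangles. *Colloq. Math. Soc. János Bolyai* 18 (1978).
14. Z. Sheng, M. Xiao. A near-linear element-kernel for d-Hitting Set. arXiv:2609.06512.
15. S. Thomassé. A $4k^2$ kernel for feedback vertex set. *ACM Trans. Algorithms* 6(2) (2010); preliminary version in *SODA* 2009.
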